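\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\OO}{\mathcal O}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Spherical rank rigidity]{Spherical rank rigidity for manifolds of large rank and for Zoll manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

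\begin{abstract}
A Riemannian $n$-manifold with $\sec\ge1$ has spherical rank at least $r$ if every geodesic carries $r$ independent parallel normal fields making curvature one with it. It is conjectured that manifolds of positive spherical rank are locally symmetric.

In this paper we prove the conjecture when there is a power of two between $n-r$ and $r+1$. This includes all $r\ge\frac{2n}3-1$, and the ranks of all the symmetric examples. For arbitrary positive rank, we prove that all geodesics are closed, and that the conjecture holds if those of the universal cover have the same length. It therefore holds in all odd dimensions and on all spheres, and in general it is reduced to Berger's conjecture on manifolds all of whose geodesics are closed.

The proof also shows that a Zoll metric on a complex, quaternionic or octonionic projective space of dimension at least two over its algebra, with geodesics of length $\pi$ and $\sec\ge1$, is the standard one.
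\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rank rigidity}

The principle of rank rigidity says that a manifold should be locally symmetric if a bound on its sectional curvature is attained, along every geodesic, by a parallel field of planes. For closed, locally irreducible manifolds and \emph{upper} bounds, this is a theorem of Ballmann \cite{Ba} and Burns--Spatzier \cite{BS} when $\sec\le0$, of Hamenst\"adt \cite{Ha} when $\sec\le-1$, and of Shankar--Spatzier--Wilking \cite{SSW} when $\sec\le1$. Lower bounds are less well understood. The principle fails for $\sec\ge0$ \cite{SS}, and for $\sec\ge-1$ it is proven in \cite{CNS} under quarter pinching.

Schmidt, Shankar and Spatzier \cite{SSS} state the conjecture that it holds for $\sec\ge1$. They study $n$-manifolds of rank at least $n-2$, and prove rigidity when $n$ is odd, when the manifold is a sphere of dimension $\ne6$, when it is K\"ahler, and when it satisfies the Raki\'c duality principle. I know of no published result for smaller rank, which is the range containing the quaternionic projective spaces and the Cayley plane. The difficulty is that the rank hypothesis concerns conjugate points at distance $\pi$, whereas the first conjugate points should be found at distance $\frac\pi2$.

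\subsection{The model spaces}\label{ssmodels}

The simply connected compact symmetric spaces of rank one, scaled so that $\min\sec=1$, will be called the \emph{models}. In the following table $m\ge2$, and $a$ is the degree of a generator of the cohomology ring.
\[
\begin{array}{|c|c|c|c|c|}
\hline
M& n& a& \text{spherical rank}& \text{length of geodesics}\\
\hline\hline
S^n& n& n& n-1& 2\pi\\
\mathbb{CP}^m& 2m& 2& n-2& \pi\\
\mathbb{HP}^m& 4m& 4& n-4& \pi\\
\mathbb{OP}^2& 16& 8& 8& \pi\\
\hline
\end{array}
\]

A manifold is \emph{Besse} if all of its geodesics are closed, and \emph{Zoll} if, moreover, they have the same prime length. Berger conjectured that simply connected Besse manifolds are Zoll. We will use the following known facts about a closed, simply connected $M^n$, $n\ge3$, with free loop space $\Lambda$.

\begin{enumerate}
\item[(F1)] If $M$ is Besse, it has the integral cohomology ring of a model (Bott--Samelson, McCleary; see \cite{Be,RW}). This defines $a$. If $M$ is Zoll with geodesics of length $L$, every geodesic has $a-1$ conjugate points in $(0,L)$, counted with multiplicity.
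\item[(F2)] If $M$ is Besse, the energy is a Morse--Bott function on $\Lambda$, and closed geodesics have index $\equiv n+1 \pmod 2$ \cite{Wi}. The energy is perfect for $H^*_{S^1}(\Lambda,M;\QQ)$, and its negative bundles are orientable if $M$ is spin. If $M$ is homeomorphic to $S^n$ with $n\ge4$, it is Zoll \cite{RW}.
\item[(F3)] If $\sec\ge1$ and $\operatorname{diam}M\ge\frac\pi2$, then $M$ is homeomorphic to a sphere or isometric to a model \cite{GS,GG,Wi}.
\end{enumerate}

For the last assertion of (F1), recall that when all normal Jacobi fields are periodic, the index of a closed geodesic equals its number $k$ of interior conjugate points. The critical manifolds of a Zoll metric then have indices $k,\ 2k+n-1,\dots$, while the homology of $(\Lambda,M)$ starts in degree $a-1$.

\subsection{Notation and the main results}\label{ssnotation}

Throughout, $M$ is a smooth, connected, complete Riemannian manifold of dimension $n\ge3$ with $\sec\ge1$. We denote by $\phi_t$ the geodesic flow on the unit tangent bundle $SM$, by $\gamma_v$ the geodesic with initial velocity $v$, and by $P_t$ parallel transport along it. The Jacobi equation reads $J''+R(J,\dot\gamma)\dot\gamma=0$. Let $\tilde R$ be $R$ minus the tensor of constant curvature one, and let $\kappa=\sec-1\ge0$. Set
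\[
E_v=\{w\perp v \mid \tilde R(P_tw,\dot\gamma_v)\dot\gamma_v=0\text{ for all }t\},\qquad r(v)=\dim E_v .
\]
Since $\kappa\ge0$, a unit vector $w\perp v$ lies in $E_v$ exactly when $\kappa(\dot\gamma_v,P_tw)\equiv0$. The \emph{spherical rank} of $M$ is $r=\min_v r(v)$. An index of notation appears in Appendix \ref{index}.

\begin{theorem}\label{main}
Let $M$ be simply connected, of spherical rank $r\ge1$. Then all geodesics of $M$ are closed. Moreover, $M$ is isometric to a model in each of the following cases:
\begin{enumerate}
\item[(a)] there is a power of two in the interval $[n-r,\ r+1]$, for example $r\ge\frac{2n}3-1$;
\item[(b)] $M$ is Zoll.
\end{enumerate}
\end{theorem}

All the models satisfy (a). No upper curvature bound is assumed, and $r(v)$ need not be constant. Combining the theorem with (F1) and (F2), and using (a) when $n=3$, we get:

\begin{corollary}
If $M$ has positive spherical rank, and either $n$ is odd or $M$ is a homotopy sphere, then $\sec\equiv1$.
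\end{corollary}

I do not prove the rank rigidity conjecture in full. The case left open is that of small rank on a cohomology projective space which is Besse but not Zoll, that is, on a counterexample to Berger's conjecture.

The core of the proof is the following statement, which does not mention rank.

\begin{theorem}\label{zoll}
Let $M$ be a simply connected Zoll manifold with $\sec\ge1$ and geodesics of length $\pi$. If $M$ is not a homotopy sphere, it is isometric to a model.
\end{theorem}

\subsection{Outline of the proof}

In Section \ref{sec:planes} we show that $\phi_{2\pi}=\id$. When $\phi_\pi=\id$, we show that every pair $(v,w)$ with $w\in E_v$ is tangent to a totally geodesic real projective plane.

In Section \ref{sec:twistor} we encode the Jacobi equation along the lines of such a plane in a holomorphic vector bundle on the dual complex plane. This is a Ward correspondence, built on the blow-down of LeBrun and Mason \cite{LM}; compare \cite{Ma}. It shows that the Jacobi fields vanishing at a variable point of a geodesic form an algebraic bundle on $\PP^1$. An argument with Stiefel--Whitney classes, of the kind introduced by Stiefel and Hopf \cite{Ho}, forces this bundle to be a sum of copies of $\OO(-1)$ and $\OO(-2)$.

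It follows that $TM$ carries an adapted complex structure in the sense of \cite{LS}. In the Zoll case, $TM$ can then be compactified as in Burns and Leung \cite{BL}. Rigidity of such manifolds was proven for spheres in \cite{BL}, for the complex projective type in \cite{LiS}, and for Blaschke manifolds in \cite{So2}. We need the remaining types, with no Blaschke hypothesis. In Section \ref{sec:complex} we therefore study the exponential map as a rational map, and show that complex geodesics between real points are real. This rules out conjugate points before $\frac\pi2$, and the theorems follow in Section \ref{sec:end}.

\section{Closed geodesics and totally geodesic planes}\label{sec:planes}

For orthonormal $v,w$ we write $v_\theta=\cos\theta\,v+\sin\theta\,w$ and $w_\theta=\partial_\theta v_\theta$.

\subsection{Periodicity}

Define $F_\pm:SM\to M\times M$ by $F_\pm(v)=(\gamma_v(0),\gamma_v(\pm\pi))$. The kernel of $d_vF_\pm$ consists of those $w\perp v$ for which the Jacobi field with $J(0)=0$, $J'(0)=w$ vanishes at $\pm\pi$. It contains $E_v$, and its dimension $\nu_\pm(v)$ is upper semicontinuous. The next lemma is analogous to the completeness of nullity foliations, cf.\ \cite{Fe}.

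\begin{lemma}\label{leaves}
On the open set where $\nu_\pm$ is locally constant, the connected components of the fibers of $F_\pm$ are open subsets of great spheres, on which $\phi_{\pm\pi}$ is the restriction of a linear isometry. If an arc $v_\theta$, $0\le\theta<\theta_0$, lies in such a component, then $\nu_\pm(v_{\theta_0})=\nu_\pm(v)$.
\end{lemma}

\begin{proof}
Take the sign $+$. Locally, $F_+$ is a submersion onto a submanifold $Z\subset M\times M$. By the first variation formula, the embedding $\Gamma(v)=(-v,\phi_\pi v)$ takes values in the bundle $S$ of normal vectors to $Z$ of length $\sqrt2$. Both manifolds have dimension $2n-1$, so $\Gamma$ is a local diffeomorphism to $S$. The two components of a normal vector have equal length on an open cone, hence each normal space is the graph of a linear isometry. This proves the first claim.

The germ of $Z$ does not change along the arc. Thus $\Gamma(SM)$ and $S$ have the same tangent space at $\Gamma(v_\theta)$ for $\theta<\theta_0$, and by continuity for $\theta=\theta_0$. The kernel of the projection to $M\times M$ has constant dimension on $TS$, which proves the second claim.
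\end{proof}

\begin{proposition}\label{periodic}
If $r\ge1$, then $\phi_{2\pi}=\id$. If $2r\ge n-1$, then $\phi_\pi$ is the differential of an isometric involution $\iota$ of $M$, which is either the identity or free.
\end{proposition}

\begin{proof}
Let $C$ be the closure of the interior of the fixed set of $\phi_{2\pi}$. On $C$, the maps $\phi_\pi$ and $\phi_{-\pi}$ agree to first order. Suppose that $C\ne SM$, and let $U$ be the subset of $SM\smallsetminus C$ where $\nu_++\nu_-$ is minimal. It is open, and $\nu_\pm$ are locally constant on it.

Take $v\in U$, a unit vector $w\in E_v$, and the largest $\theta_0\le\pi$ such that $v_\theta\in U$ for $0\le\theta<\theta_0$. By Lemma \ref{leaves}, both $\phi_{\pi}v_\theta$ and $\phi_{-\pi}v_\theta$ run along great circles for $0\le\theta\le\theta_0$. If $\theta_0=\pi$, this gives $-\phi_\pi v=\phi_\pi(-v)=-\phi_{-\pi}v$. Otherwise $v_{\theta_0}\notin U$, although $\nu_\pm$ have not jumped, so $v_{\theta_0}\in C$. The two great circles then agree to first order at $\theta_0$, hence coincide. In both cases $\phi_{2\pi}v=v$. Thus $U\subset C$, a contradiction.

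Now let $2r\ge n-1$. By the lemma, the open set where $\nu_+$ is minimal is foliated by complete great spheres of dimension $\ge r$. Any two of these in the same $S_pM$ meet, so they must be open in $S_pM$. Hence $\nu_+\equiv n-1$, and $\iota(p)=\gamma_v(\pi)$ does not depend on $v\in S_pM$. Since $\iota(\gamma_v(t))=\gamma_v(t+\pi)$, we have $d\iota=\phi_\pi$. The equality $\phi_\pi v=-v$ is impossible, so at a fixed point the involution $d\iota$ would be the identity, and then $\iota=\id$.
\end{proof}

\subsection{Rank and index}\label{ssindex}

\emph{From here to the end of Section \ref{sec:complex}, we assume that $\phi_\pi=\id$.} We do not assume that $M$ is simply connected. All normal Jacobi fields are $\pi$-periodic, so $\gamma_v(\pi)$ is conjugate to $\gamma_v(0)$ with multiplicity $n-1$. The number $k$ of conjugate points in $(0,\pi)$ is therefore independent of $v$.

\begin{lemma}\label{rankindex}
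The space $E_v$ is the kernel of the quadratic form $\int_0^\pi\sin^2t\,\langle\tilde R(P_tw,\dot\gamma_v)\dot\gamma_v,P_tw\rangle\,dt$ on $v^\perp$, and $r(v)\ge n-1-k$.
\end{lemma}

\begin{proof}
This nonnegative form is minus the index form of the fields $\sin t\,P_tw$, so its rank is at most $k$. If $w$ is in its kernel, $\sin t\,P_tw$ is a Jacobi field on $[0,\pi]$. Periodicity gives $P_\pi w=-w$, hence $w\in E_v$.
\end{proof}

\subsection{Planes}\label{ssplanes}

A \emph{plane} is a totally geodesic isometric immersion $\Sigma:\RP^2\to M$, where $\RP^2$ has curvature one.

\begin{proposition}\label{planes}
Every orthonormal pair $(v,w)$ with $w\in E_v$ is tangent to a plane.
\end{proposition}

\begin{proof}
Let $c(t,\theta)=\gamma_{v_\theta}(t)$ for $0\le t\le\pi$, and set $T=\partial_tc$, $J=\partial_\theta c$, $W=P_tw_\theta$. Write $\kappa=\kappa(T,W)$ and
\[
G=\sin t\;\tilde R(W,T)T,\qquad b=\tilde R(W,T)W,\qquad \epsilon(\theta)^2=\int_0^\pi\kappa\sin^2t\,dt .
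\]
We show by Gronwall's lemma that $G\equiv0$. A smooth nonnegative function on a closed manifold satisfies $|d\kappa|\le C\sqrt\kappa$. Applied on the manifold of orthonormal pairs, this shows that $\tilde R(W,T)T$, $b$, and the covector $\langle(\nabla_\bullet R)(W,T)T,W\rangle$ are all $O(\sqrt\kappa)$. In particular, $\|G\|_{L^2}=O(\epsilon)$.

The field $Y=\sin t\,W$ satisfies $Y''+R(Y,T)T=G$, and has the same initial data as $J$. Hence $J=\sin t\,W+O(\epsilon)$ and $\nabla_\theta T=J'=\cos t\,W+O(\epsilon)$. Integrating $\nabla_t\nabla_\theta W=R(T,J)W$, we get $\nabla_\theta W=-\cos t\,T+O(\epsilon)$. The second Bianchi identity gives $(\nabla_WR)(W,T)T=b'+O(\sqrt\kappa)$. Therefore
\begin{align*}
\nabla_\theta G&=\sin^2t\,(\nabla_WR)(W,T)T+\sin t\cos t\;b+O(\epsilon)\\
&=(\sin^2t\;b)'+O(\sqrt\kappa\,\sin t)+O(\epsilon).
\end{align*}
In an orthonormal frame which is parallel in $t$ and smooth in $\theta$, it follows that
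\begin{equation}\label{gron1}
\|\partial_\theta G\|_{H^{-1}(0,\pi)}\le C\epsilon .
\end{equation}

On the other hand, the Jacobi operator $H^1_0(0,\pi)\to H^{-1}(0,\pi)$ on normal fields is symmetric and Fredholm, with kernel of constant dimension $n-1$. Thus the component $Y^\perp$ of $Y$ orthogonal to the kernel satisfies $\|Y^\perp\|_{H^1}\le C\|G\|_{H^{-1}}$, uniformly in $\theta$, and
\begin{equation}\label{gron2}
\epsilon^2=\int_0^\pi\langle G,Y\rangle=\int_0^\pi\langle G,Y^\perp\rangle\le C\|G\|^2_{H^{-1}} .
\end{equation}
Since $G=0$ at $\theta=0$, \eqref{gron1} and \eqref{gron2} give $G\equiv0$ and $\epsilon\equiv0$.

The formulas for $J$, $\nabla_\theta T$ and $\nabla_\theta W$ now hold without error terms. They say that $c$ is a totally geodesic isometric immersion of the unit sphere, in polar coordinates. It factors through $\RP^2$, because $\phi_\pi=\id$.
\end{proof}

Thus the compact set $\E$ of orthonormal pairs $(v,w)$ with $w\in E_v$ is identified with the set of planes. The group $\SO(3)$ acts on it freely, by reparametrization. \emph{To the end of Section \ref{sec:complex}, we assume that $r\ge1$.}

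\section{The twistor bundle of a plane}\label{sec:twistor}

\subsection{Construction}\label{sstwistor}

Let $\check\PP$ be the complex projective plane of lines in $\mathbb{CP}^2$. For $x\in\mathbb{CP}^2$, let $L_x\subset\check\PP$ be the pencil of lines through $x$.

\begin{proposition}\label{twistor}
Let $\Sigma$ be a plane, with normal bundle $N$. There is a canonical holomorphic vector bundle $\W$ on $\check\PP$, with a real structure and depending smoothly on $\Sigma$, such that:
\begin{enumerate}
\item its fiber at a real line $\ell$ is the complexified space of $N$-valued Jacobi fields along $\ell$;
\item for real $x$, $\W|_{L_x}\simeq\OO(1)^{n-2}\oplus\OO^{n-2}$, and at real $\ell\in L_x$ the first summand consists of the fields vanishing at $x$;
\item $\W\simeq\W^*(1)$;
\item a section of $N$ which is a Jacobi field along every line defines a holomorphic section of $\W$.
\end{enumerate}
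\end{proposition}

\begin{proof}
Pull $N$ back to $\RR^3\smallsetminus\{0\}$, and replace a field $J$ by $f(x)=|x|J([x])$. After twisting $N$ by the flat M\"obius line bundle, we have $f(cx)=cf(x)$ for all real $c\neq0$. Along an affine line with direction $y$, the Jacobi equation becomes
\[
\nabla_y\nabla_yf+Q_x(y)f=0,\qquad Q_x(y)=\tilde R(\,\cdot\,,y)y,
\]
where $y$ is projected to $T_{[x]}\RP^2$. Notice that $Q_x(y)$ is a quadratic polynomial in $y$.

Let $Z$ be the manifold of pairs consisting of a real point $[x]$ and a complex line $\ell=\langle x,y\rangle$ through it, and let $Z_\RR$ be the hypersurface where $\ell$ is real. The projection $Z\to\check\PP$ is the real blowup of the surface of real lines. In a chart $x=(1,x_1,x_2)$, $y=(0,1,\lambda)$, it is given by $(\lambda,\eta)=(\lambda,x_2-\lambda x_1)$, and it sends
\begin{equation}\label{fields}
\partial_{\bar\lambda}\mapsto\partial_{\bar\lambda}-x_1\partial_{\bar\eta},\qquad \partial_1+\lambda\partial_2\mapsto(\lambda-\bar\lambda)\partial_{\bar\eta}.
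\end{equation}

Define a bundle on $Z$ whose elements are pairs $f,g\in N_x\otimes\CC$, subject to
\[
(x,y,f,g)\sim(cx,\ c'y+c''x,\ cf,\ c'g+c''f)\qquad(c\in\RR^\times,\ c'\in\CC^\times,\ c''\in\CC).
\]
Lift the two vector fields of \eqref{fields} to the commuting operators $\partial_{\bar\lambda}$ and
\[
\mathcal D(f,g)=(\nabla_yf-g,\ \nabla_yg+Q_x(y)f).
\]
These lifts are compatible with changes of chart. For real $\lambda$ this is the invariance of the Jacobi equation, and the identities involved are rational in $\lambda$. We obtain a holomorphic bundle on the set of non-real lines.

To extend it, choose a smooth local frame of the bundle of Jacobi fields over the surface of real lines. \emph{Since Jacobi fields are periodic}, their $1$-jets give a frame $(u_i)$ over the whole preimage in $Z_\RR$, with $\mathcal Du_i=0$. By Borel's lemma, extend the $u_i$ off $Z_\RR$ so that $\partial_{\bar\lambda}u_i$ is flat, that is, vanishes to infinite order on $Z_\RR$. Such extensions are unique up to flat terms. Since $\mathcal Du_i$ is an extension of zero of the same kind, it is flat as well.

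The vector fields \eqref{fields} degenerate only to finite order, and flat functions descend smoothly from the blowup. Hence, in the frame $(u_i)$, the $\bar\partial$-operator has smooth coefficients on $\check\PP$. By the uniqueness just noted, two such frames differ, up to flat terms, by an almost holomorphic extension to $\check\PP$ of their transition matrix. We have thus defined a smooth bundle $\W$ on $\check\PP$ with an integrable $\bar\partial$-operator. All choices can be made smoothly in parameters, and complex conjugation gives the real structure.

Property (1) is clear. The line $L_x$ is the fiber of $Z$ over $[x]$. On it, the subbundle $f=0$ is $N_x\otimes\OO(1)$ and the quotient is trivial, which gives (2). The Wronskian $\langle f_1,g_2\rangle-\langle f_2,g_1\rangle$ gives (3). A section as in (4) defines the section $(f,\nabla_yf)$, which is killed by both operators and is continuous on $\check\PP$, hence holomorphic.
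\end{proof}

\subsection{Rationality of Jacobi fields}\label{ssrational}

Let $\mathcal J_v$ be the complexified space of normal Jacobi fields along $\gamma_v$. We identify the time $t\in\RR/\pi\ZZ$ with the real point $[\cos t:\sin t]$ of $\PP^1$. In a parallel normal frame, let $A(t),B(t)$ be the matrix solutions of the Jacobi equation with $A(0)=B'(0)=I$ and $A'(0)=B(0)=0$.

\begin{proposition}\label{rational}
For every $v\in SM$, there is an algebraic subbundle $K_v\subset\mathcal J_v\otimes\OO_{\PP^1}$ whose fiber at a real point consists of the fields vanishing there. Moreover,
\begin{equation}\label{algebraic}
E_v=\{w\perp v\mid(\nabla^i_{v,\dots,v}\tilde R)(w,v)v=0\text{ for all }i\ge0\}.
\end{equation}
\end{proposition}

\begin{proof}
Realize $\gamma_v$ as a line $\ell$ of a plane. Let $\beta:\tilde\PP\to\check\PP$ be the complex blowup of the point $\ell$, and $\varpi:\tilde\PP\to\PP^1$ its ruling, whose fibers are the $L_x$ with $x\in\ell$. Restriction to the exceptional curve gives a map
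\begin{equation}\label{directimage}
\varpi_*\beta^*\W(-1)\to\W_\ell\otimes\OO_{\PP^1}.
\end{equation}
By Proposition \ref{twistor}(2), its image at a real point $x$ consists of the $N$-valued fields vanishing at $x$. We take its saturation, and add the copy of $\OO(-1)$ given by the fields tangent to the plane.

It follows that $A^{-1}B$ is analytic near $t=0$, and so is its derivative $(A^TA)^{-1}$. As $A^TA'$ is symmetric, $A$ solves the analytic equation $A'=\frac12A(A^TA)^{-1}(A^TA)'$. Hence the curvature $-A''A^{-1}$ is analytic. This applies at every point of every geodesic, and implies \eqref{algebraic}.
\end{proof}

\subsection{Exclusion of spheres}

\begin{proposition}\label{nospheres}
If all geodesics have prime length $\pi$, then $M$ is not a homology sphere.
\end{proposition}

\begin{proof}
We use coefficients in $\FF_2$. Suppose that $M$ is a homology sphere, and let $y$ generate $H^n(M)$. For $p\in M$, the exponential map induces
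\begin{equation}\label{Phi}
\Phi:\PP(\RR\oplus T_pM)=\RP^n\to M,\qquad[\cos t:\sin t\;v]\mapsto\gamma_v(t).
\end{equation}

I claim that $\Phi$ has odd degree. As $p$ varies, we get a map of the same degree from an $\RP^n$-bundle $Y$ over $M$ to $M\times M$. It intertwines the involution $(v,t)\mapsto(\phi_tv,-t)$ with the interchange of factors. It is a diffeomorphism from a neighborhood of $\{t=0\}$ to a neighborhood of the diagonal, and both involutions are free elsewhere. Remove these neighborhoods and glue the complements. We obtain a closed manifold with a free involution, and an equivariant map to $M\times M$ of degree $\deg\Phi+1$. The class $y\times y$ extends to equivariant cohomology, so its pullback comes from the quotient manifold, and evaluates to zero. This proves the claim.

Let $\alpha\in H^1(\PP TM)$ be the tautological class. Then $\alpha^{n-1}$ spans $H^{n-1}(\PP TM)$, and $\alpha^n=0$, since the Stiefel--Whitney classes of $M$ vanish. Integrating $y$ over the closed geodesics gives a class in $H^{n-1}(\PP TM)$, whose value on $\PP T_pM$ is $\deg\Phi$. This class is therefore $\alpha^{n-1}$.

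Let $\mathcal P=\E/\SO(3)$. The associated $\RP^2$-bundle over $\mathcal P$ maps to $M$, and $y$ pulls back to $y_0+y_1\xi+y_2\xi^2$, where $y_i\in H^*(\mathcal P)$ and $\xi$ is the tautological class. The associated flag bundle is $\mathcal F=\{([v],[w])\mid w\in E_v\}$. Its three tautological classes satisfy $\xi_0+\xi_1+\xi_2=0$, and $\alpha$ pulls back to $\xi_0+\xi_1=\xi_2$. Integration over the line spanned by the first two axes sends $1,\xi,\xi^2$ to $0,1,\xi_0+\xi_1$. Thus
\[
\alpha^{n-1}=y_1+y_2\xi_2\quad\text{in }H^*(\mathcal F).
\]
Multiplying by $\alpha$ gives $y_1\xi_2+y_2\xi_2^2=0$. By Leray--Hirsch, $y_1=y_2=0$, so $\alpha^{n-1}=0$ on $\mathcal F$.

However, the linear equations \eqref{algebraic} have polynomial coefficients in $v\in T_pM$, and always have a nonzero solution. So $\mathcal F$ has a rational section over $\PP T_pM$. Resolving its indeterminacy, we find a closed manifold mapping to $\mathcal F$, with degree one over $\PP T_pM$. On it $\alpha^{n-1}\neq0$, a contradiction.
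\end{proof}

\subsection{The splitting type}

\emph{To the end of Section \ref{sec:complex}, we assume that $n-r\le2^e\le r+1$ for some $e$.} Call $v$ \emph{generic} if $r(\cdot)$ is constant near $v$. Generic vectors are dense.

\begin{proposition}\label{splitting}
For generic $v$, the bundle $K_v$ is a sum of copies of $\OO(-1)$ and of at most $n-1-r(v)$ copies of $\OO(-2)$.
\end{proposition}

\begin{proof}
Write $K_v=\bigoplus_i\OO(-d_i)$. Then $d_i\ge1$, since no nonzero Jacobi field vanishes everywhere. The fields with values in $P_tE_v$ contribute a summand $\OO(-1)^{r(v)}$. Let $K^\perp$ be the complementary summand, given by the fields orthogonal to $P_tE_v$. Its rank is $n-1-r(v)<2^e$. Suppose that $d=\max d_i\ge3$, and let $s\ge1$ and $s'\geq 0$ be the multiplicities of $d$ and $d-1$. Then $s+s'<2^e$.

For a unit vector $w\in E_v$, consider the plane determined by $(v,w)$, with the basis vectors $e_0,e_1,e_2$ of $\RR^3$ corresponding to the base point, $v$ and $w$. Then $\gamma_v$ is the line $\ell=\langle e_0,e_1\rangle$. By Lemma \ref{rankindex}, $\E\to SM$ is a smooth sphere bundle near $v$. So every variation of $\gamma_v$ extends to a variation of the plane. By Proposition \ref{twistor}(4), the fiber $\W_\ell$ is generated by global sections.

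Consequently, for every complex $x\in\ell$, the summands of $\W|_{L_x}$ have degree $\ge0$. By Proposition \ref{twistor}(3), they have degree $\le1$. Hence $R^1\varpi_*\beta^*\W(-1)=0$, and \eqref{directimage} is the inclusion of the subbundle $K^\perp\oplus\OO(-1)^{r(v)-1}$.

Let $\mathcal I$ be the ideal sheaf of the point $\ell$. For $j\ge0$, the global sections of $\W(j)$ generate its $j$-jets at $\ell$. Thus, for all $j\ge-1$,
\begin{align}
H^1(\check\PP,\W(j))&=H^1(\check\PP,\W(j)\otimes\mathcal I^{j+1})\nonumber\\
&=H^1(\tilde\PP,\beta^*\W(-1)\otimes\varpi^*\OO(j+1))=H^1(\PP^1,K^\perp(j+1)).\label{coh}
\end{align}
Let $V_j$ be the real form of the last space. It does not depend on $w$, and
\[
\dim V_{d-3}=s,\qquad\dim V_{d-4}=2s+s'.
\]

A nonzero $x\in\RR^3$ is a section of $\OO_{\check\PP}(1)$ with divisor $L_x$, and $H^1(L_x,\W(d-3))=0$. Through \eqref{coh}, multiplication by $x$ therefore gives a \emph{surjection}
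\[
\mu(w,x):V_{d-4}\to V_{d-3}.
\]
It is linear in $x$. It is continuous in $w$, because \eqref{coh} is induced by a smooth family of bundle maps $\varpi^*K^\perp(j+1)\to\beta^*\W(j)$, and the cohomology groups have constant dimension. For $x\in\langle e_0,e_1\rangle$, it is multiplication by the corresponding section of $\OO_{\PP^1}(1)$, so it does not depend on $w$. Finally, it is unchanged if we change the signs of both $w$ and the last coordinate of $x$, since this only reparametrizes the plane.

Thus $(x_0,x_1,x_2w)\mapsto\mu(w,x)$ is a well-defined, continuous, odd map on the unit sphere of $\RR^2\oplus E_v$. It defines a surjection over $\RP^{r(v)+1}$ from a trivial bundle of rank $2s+s'$ onto $s$ copies of the tautological line bundle. The kernel has rank $s+s'<2^e$, and total Stiefel--Whitney class $(1+\xi)^{-s}$. The coefficient of $\xi^{2^e}$ in this class is $\binom{2^e+s-1}{2^e}$, which is odd since $1\le s<2^e$. As $2^e\le r(v)+1$, this is a contradiction.
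\end{proof}

Set $\Psi_v=-B^{-1}A$. This symmetric matrix describes the fibers of $K_v$ as graphs, and $\partial_t\Psi_v=(B^TB)^{-1}$ is positive definite.

\begin{corollary}\label{herglotz}
We have $k\le n-1-r$. For \emph{every} $v$, $\Psi_v$ is a rational function of $\zeta=-\cot t$ with only real poles. For $\im\zeta>0$, it depends smoothly on $v$, and $\im\Psi_v(\zeta)$ is positive definite.
\end{corollary}

\begin{proof}
Let $v$ be generic, and let $K_v(0)$ be the fiber at $t=0$. The determinant of $K_v\to(\mathcal J_v/K_v(0))\otimes\OO$ has $\sum d_i$ zeros. At least $n-1+k$ of them are real, namely $t=0$ and the conjugate points. By Proposition \ref{splitting} and Lemma \ref{rankindex},
\[
n-1+k\le\sum d_i\le(n-1)+(n-1-r(v))\le n-1+k .
\]
So $k=n-1-r(v)$, and all zeros are real.

For any $v$, let $\chi_v(\zeta)$ be the monic polynomial of degree $k$ whose roots are the conjugate points. These are the zeros of $\det B$ in $(0,\pi)$, so $\chi_v$ is smooth in $v$ by Malgrange's preparation theorem. The poles of $B^{-1}$ are simple, and $\Psi_v=\zeta I+O(1)$ at infinity. Hence, for generic $v$, $\chi_v\Psi_v$ is a polynomial of degree $k+1$. By interpolation at $k+2$ small values of $t$, the same holds for all $v$, with smooth coefficients. Since $\Psi_v$ increases on the real axis,
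\[
\Psi_v(\zeta)=\zeta I+C_0-\sum_{i\ge1}\frac{C_i}{\zeta-\zeta_i},
\]
with $C_0$ and the $\zeta_i$ real, and $C_i$ positive semidefinite for $i\geq 1$.
\end{proof}

\section{The complexified exponential map}\label{sec:complex}

In this section we assume, in addition, that all geodesics have prime length $\pi$. Our goal is the following:

\begin{theorem}\label{noconjugate}
No geodesic has a conjugate point in $(0,\frac\pi2)$.
\end{theorem}

\subsection{The compactified tangent bundle}\label{sstube}

Identify $T_v(TM)$ with the space of all Jacobi fields along $\gamma_v$, for $v\in TM$ of any length. Let $\mathcal L_v(t)$ be the complexified subspace of those vanishing at time $t$. For real $t$ this distribution is involutive, being the pullback of the vertical one under the geodesic flow. By Corollary \ref{herglotz}, for $v\neq0$ it continues analytically to the upper half-plane, smoothly in $v$, and is transverse there to its conjugate. Involutivity persists under analytic continuation. Thus $T^{0,1}=\mathcal L(i)$ defines a complex structure off the zero section; this description is that of Hall and Kirwin \cite{HK}.

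The structure extends smoothly across the zero section. Indeed, for $v=sv_0$ with $|v_0|=1$, the subspace $\mathcal L_v(i)$ is described by the matrix $s^{-1}(A^{-1}B)(is)$ of the geodesic $\gamma_{v_0}$, where we include the tangential direction. This matrix is smooth in $(s,v_0)$ and equals $iI$ at $s=0$. Its Taylor coefficient of order $j$ in $s$ is a homogeneous polynomial of degree $j$ in $v_0$. It is therefore smooth in $v$.

We have obtained an adapted complex structure \cite{LS} on all of $X^\circ:=TM$. This means that the curves $\gamma(t+is):=s\dot\gamma(t)$ are holomorphic. They meet $M$ only at real times. Jacobi fields extend holomorphically along them, and $\mathcal L_v(z)$ is the space of those vanishing at $z$. By Corollary \ref{herglotz}, \emph{there are no conjugate points at non-real times}. By a theorem of Lempert \cite{Le}, a metric admitting an adapted complex structure is real analytic.

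We use the compactification of \cite[\S3]{BL}; see also \cite{LiS,So1}. \emph{If the geodesic flow is a free circle action on $SM$, and the adapted structure exists on all of $TM$, then $X^\circ=X\smallsetminus D$, where $X$ is a smooth projective variety and $D\simeq SM/S^1$ is a smooth ample divisor. Each complexified geodesic closes up to a rational curve, meeting $D$ transversally at $e^{2it}=0$ and $e^{2it}=\infty$.} The map $v\mapsto-v$ extends to a real structure on $X$, with real locus $M$.

\begin{lemma}\label{cometric}
The metric on $T^*M$ extends holomorphically to $T^*X^\circ$, possibly as a degenerate form.
\end{lemma}

\begin{proof}
Let $h$ be holomorphic on $X^\circ$. Along a real geodesic,
\[
\langle dh,dh\rangle=(\partial_th(\gamma_v(t)))^2+\omega\,(\partial_t\Psi_v)\,\omega^T,
\]
where the row vector $\omega$ is the derivative of $h(\gamma_v(t))$ with respect to $v\in S_pM$. The right hand side is holomorphic in non-real $t$ and real analytic in $v$. It defines a real analytic extension of $\langle dh,dh\rangle$ to $X^\circ$, which is holomorphic near $M$, hence everywhere. Since $X^\circ$ is affine, the lemma follows by polarization.
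\end{proof}

\subsection{The base locus}\label{ssbase}

Fix $p\in M$, and consider the map $\Phi$ of \eqref{Phi}. Use orthonormal coordinates $(x_0,\dots,x_n)$ on $\RR\oplus T_pM$, and set
\[
q=x_0^2+\dots+x_n^2,\qquad\varrho=x_0^2/q=\cos^2t.
\]
Choose $j$ such that $jD$ is very ample, and a real basis $h_0=1,h_1,\dots$ of $H^0(X,jD)$. On every geodesic, $h_i$ is a trigonometric polynomial of degree $\le j$ in $2t$. In the chart $x_0=1$, the smooth function $f_i=q^j\cdot(h_i\circ\Phi)$ is thus a polynomial of degree $\le2j$ on each line through the origin. Hence it equals its Taylor polynomial.

So $\Phi$ extends to a rational map $\PP^n\dashrightarrow X$, given by forms $f_i$ of degree $2j$, with $f_0=q^j$. It is a morphism from $\{q\ne0\}$ to $X^\circ$. Let $\mathcal B\subset\{q=0\}$ be the set of common zeros of the $f_i$.

For a holomorphic arc $c(s)$ in $\CC^{n+1}\smallsetminus\{0\}$ with $q(c)\not\equiv0$, set $m(c)=\frac1j\min_i\ord_sf_i(c)$. The smoothness of $X$ enters through the fact that this is an \emph{integer}:
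\begin{equation}\label{integer}
m(c)=\ord_sq(c)-\ord_s(\Phi\circ c)^*D\in\ZZ .
\end{equation}

\begin{lemma}\label{baselocus}
If $c(0)\in\mathcal B$, then $\ord_sx_0(c)\ge m(c)\geq 1$.
\end{lemma}

\begin{proof}
Let $b=c(0)$. Applying \eqref{integer} to general lines through $b$, we see that all $f_i$ vanish to order $\ge j$ at $b$, and likewise at $\bar b$. These are distinct points of $\PP^n$, since $q$ has no real zeros. On the real line joining them, all $f_i$ are therefore proportional, and $\Phi$ is constant. By the Gauss lemma, $t$ is constant on this line too. Every line meets the hyperplane $x_0=0$, so this one lies in it. In particular, $x_0(\bar b)=0$.

Write $f_i(c(s)+z\bar b)=\sum_{l=0}^jp_{il}(s)z^l$ and $o_l=\min_i\ord_sp_{il}$, and abbreviate $m=m(c)$. Then $o_0=jm$. Also $o_j=0$, as one sees from $f_0$. Consider the concave function
\[
\psi(\lambda)=\tfrac1j\min_l(o_l+l\lambda),\qquad\lambda>0 .
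\]
For positive integers $\alpha,\alpha'$ and general $\eta$, apply \eqref{integer} to the arc $c(s^\alpha)+\eta s^{\alpha'}\bar b$. This gives $\alpha\psi(\alpha'/\alpha)\in\ZZ$, so the slopes of $\psi$ are integers. Hence $\psi(\lambda)=\min(\lambda,m)$, and $o_l\ge(j-l)m$ for all $l$. It follows that, at $z=1$,
\[
\partial_z\,h_i(\Phi(c(s)+z\bar b))=O(s^m).
\]
Near the real point $b+\bar b$, the Gauss lemma expresses $d(\cos t)$ as a combination of the $d(h_i\circ\Phi)$ with analytic coefficients. Therefore the $z$-derivative of
\[
\cos t=x_0(c(s))\,q(c(s)+z\bar b)^{-1/2}
\]
is $O(s^m)$ as well. The second factor has nonzero $z$-derivative at $(s,z)=(0,1)$, so $x_0(c(s))=O(s^m)$.
\end{proof}

\begin{corollary}\label{proper}
For compact $C\subset X^\circ$ and $\delta>0$, the set $\{x\mid q(x)\neq0,\ \Phi(x)\in C,\ |\varrho(x)|\ge\delta\}$ is compact. The map $\Phi$ has finite fibers on $U=\{x_0q\ne0\}$.
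\end{corollary}

\begin{proof}
If the first claim fails, curve selection in the closure of the graph of $(\Phi,\varrho)$ gives an arc $c$ with $q(c(0))=0$, along which $\Phi$ has a limit in $X^\circ$ and $\varrho$ does not tend to zero. Then $c(0)\in\mathcal B$, and $\ord_sq(c)=m(c)$ by \eqref{integer}. Lemma \ref{baselocus} gives $\ord_s\varrho(c)\ge m(c)>0$, a contradiction.

Suppose that an irreducible closed curve in $\{q\neq0\}$ meets $U$ and lies in a fiber. By the first claim, $\varrho$ is bounded on it, hence a nonzero constant. The curve is then compact, which is impossible in an affine variety.
\end{proof}

\subsection{Complex geodesics between real points}

For $v\in T_pM\otimes\CC$ with $\langle v,v\rangle=1$, and $t\in\CC$, put $c_v(t)=\Phi([\cos t:\sin t\;v])\in X^\circ$.

\begin{lemma}\label{momentum}
On the set $\sin2t\ne0$, there is a holomorphic covector $\xi_v(t)\in T^*_{c_v(t)}X$ whose pullback to the space of pairs $(v,t)$ is $dt$. For each $v$, the curve $t\mapsto\xi_v(t)$ is a unit speed orbit of the holomorphic cogeodesic vector field given by Lemma \ref{cometric}.
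\end{lemma}

\begin{proof}
The equation $\eta\circ d\Phi=d\varrho$ defines a rational section $\eta$ of $\Phi^*T^*X$ on $\{q\neq0\}$. If it had a polar divisor, this would meet a general real line through $[1:0]$ inside $\{q\ne0\}$. But at the real points of such a line, $\eta=-\sin2t\,\langle\dot\gamma,\cdot\rangle$ is analytic, by the Gauss lemma. At its non-real points $\Phi$ is \'etale, by \S\ref{sstube}. So $\eta$ is regular, and we set $\xi=-\eta/\sin2t$. The last assertion holds for real $(v,t)$, hence everywhere.
\end{proof}

\begin{proposition}\label{real}
If $x\in U$, $\varrho(x)\ne1$ and $\Phi(x)\in M$, then $x$ is real.
\end{proposition}

\begin{proof}
Consider $\tau=|\im t|$ on $\Phi^{-1}(M)\subset\{q\neq0\}$. It is a continuous function of $\varrho$, and vanishes exactly when $\varrho\in[0,1]$. By Corollary \ref{proper}, it attains its maximum. It suffices to show that every maximum point with $\varrho\neq0,1$ is real. Indeed, the maximum is then zero, so every point is a maximum point.

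Let $x=[\cos t_0:\sin t_0\;v]$ be such a point, with $\im t_0\ge0$. Let $\sigma(s)$ be a real analytic arc in $M$ starting at $\Phi(x)$. Since $\Phi$ is finite near $x$, the arc lifts, for small $s\ge0$, to a Puiseux arc starting at $x$. Along the lift, $\frac{dt}{ds}=\xi(\sigma'(s))$, which tends to $\xi_v(t_0)(\sigma'(0))$ as $s\to0$. By maximality, this number has nonpositive imaginary part. As $\sigma'(0)$ is an arbitrary real vector, $\xi_v(t_0)$ is a real covector.

By Lemma \ref{momentum} and the uniqueness of orbits, there is a real geodesic $\gamma$ with $c_v(t_0+z)=\gamma(z)$ for small $z$, hence for all $z\in\CC$. Then $\gamma(-t_0)=p\in M$, so $t_0$ is real, and so is $v=\dot\gamma(-t_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noconjugate}]
We use the principle that a finite map with only real points over real points is unramified there, cf.\ \cite{KS}. Suppose that a geodesic from $p$ has a conjugate point in $(0,\frac\pi2)$. By the Morse index theorem, so do all nearby geodesics from $p$. Hence some component of the ramification divisor of $\Phi$ has a Zariski dense set of real points with $0<\varrho<1$. Since $\Phi$ has finite fibers on $U$, at a general such point it has the form $(z_1,z_2,\dots,z_n)\mapsto(z_1^l,z_2,\dots,z_n)$ in real analytic coordinates, with $l\ge2$. So there are non-real points, arbitrarily close to it, with real image. This contradicts Proposition \ref{real}.
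\end{proof}

\section{Completion of the proofs of the main theorems}\label{sec:end}

\subsection{Zoll manifolds}

\begin{proof}[Proof of Theorem \ref{zoll}]
By (F1), $a\in\{2,4,8\}$, $n\ge2a$ and $k=a-1$. Lemma \ref{rankindex} gives $r\ge n-a$, so $r\geq 1$ and $n-r\le a\le r+1$. Thus Theorem \ref{noconjugate} applies. The conjugate radius is at least $\frac\pi2$, and no closed geodesic is shorter than $\pi$. By Klingenberg's lemma, the injectivity radius is at least $\frac\pi2$, hence so is the diameter. The theorem follows from (F3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, case \textup{(b)}]
By Proposition \ref{periodic}, all geodesics are closed, and their common length $L$ divides $2\pi$. For $w\in E_v$, the Jacobi field $\sin t\,P_tw$ is $L$-periodic, so $L=\pi$ or $L=2\pi$. If $L=\pi$, apply Proposition \ref{nospheres} and Theorem \ref{zoll}.

Let $L=2\pi$. Since $\sec\ge1$, each geodesic has at least $n-1$ conjugate points in $(0,\pi]$. Reversing it, we see that it has at least $n-1$ in $[\pi,2\pi)$. By (F1), it has at most $n-1$ in $(0,2\pi)$, so they all occur at $\pi$. The index form on $[0,\pi]$ is then nonnegative. Evaluating it on the fields $\sin t\,P_tw$ gives $\kappa\equiv0$.
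\end{proof}

\subsection{Large rank}

\begin{proof}[Proof of Theorem \ref{main}, case \textup{(a)}]
The hypothesis implies $2r\ge n-1$. By Proposition \ref{periodic}, $M/\iota$ is a manifold on which $\phi_\pi=\id$. By Corollary \ref{herglotz}, $k\le n-1-r\le\frac{n-1}2$. If $k=0$, Lemma \ref{rankindex} gives $\sec\equiv1$. Assume that $k\ge1$. We will show that $M$ is Zoll, so that case (b) applies.

Set $\lambda=n-1+k$. A geodesic segment of length in $(i\pi,(i+1)\pi)$ has index in $[i\lambda,i\lambda+k]$. On the other hand, by (F1), the based loop space of $M$ has nonzero rational homology in every degree divisible by $n+a-2$. So the subgroup of $\ZZ/\lambda\ZZ$ generated by $n+a-2$ consists of residues in $[0,k]$. Since $k<\lambda/2$, this subgroup is trivial. As $n+a-2<2\lambda$, we conclude that $k=a-1$. In particular, $M$ is not a homotopy sphere, $n$ is even, and $k$ is odd.

Counting the sign changes of $\det B$ gives $\det B'(\pi)=(-1)^{n-1+k}=1$. Hence $\iota$ preserves orientation. By Synge's theorem it cannot be free, so $\iota=\id$ and $\phi_\pi=\id$ on $SM$.

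The closed geodesics of length $\pi$ now form a critical manifold $SM\subset\Lambda$ of index $a-1$. Suppose that some geodesic has a smaller prime length. Its index is at most that of its iterate of length $\pi$. So there is a second critical manifold of index $\le a-1$.

If $a\ge4$, then $M$ is spin. By (F2), the groups $H^i_{S^1}(\Lambda,M;\QQ)$ with $i\le a-1$ then have total dimension at least two. But $H_i(\Lambda,M)$ vanishes for $i<a-1$, and is $\ZZ$ for $i=a-1$, a contradiction.

If $a=2$, all indices are odd by (F2), and closed geodesics longer than $\pi$ have index $\ge n-1\geq 3$. Consider the last critical level below length $\pi$ which contains a critical manifold of index one. The sublevel set just above it has nonzero $H_1(\,\cdot\,,M;\FF_2)$. Critical manifolds of index $\ge3$ do not change this group. Passing the level of $SM$, which is simply connected and has index one, raises its dimension by one. Thus $\dim H_1(\Lambda,M;\FF_2)\ge2$, which contradicts $\pi_1(\Lambda)=\pi_2(M)=\ZZ$.
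\end{proof}

\appendix
\section{Index of notation}\label{index}

\begin{description}
\item[$a$, $\Lambda$] The degree of a generator of $H^*(M)$, and the free loop space, \S\ref{ssmodels}.
\item[$\tilde R$, $\kappa$] The curvature in excess of one, \S\ref{ssnotation}.
\item[$E_v$, $r(v)$, $r$] The parallel fields of curvature one, their dimension, and its minimum, \S\ref{ssnotation}.
\item[$k$] The number of conjugate points in $(0,\pi)$, \S\ref{ssindex}.
\item[$\E$] The space of planes, \S\ref{ssplanes}.
\item[$\check\PP$, $L_x$, $\W$] The dual plane, its pencils, and the twistor bundle, \S\ref{sstwistor}.
\item[$A$, $B$, $K_v$] The Jacobi matrices, and the bundle of Jacobi fields vanishing at a point, \S\ref{ssrational}.
\item[$\Psi_v$] The matrix $-B^{-1}A$.
\item[$X^\circ$, $X$, $D$] The tangent bundle as a complex manifold, its compactification, and the divisor at infinity, \S\ref{sstube}.
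\item[$\Phi$, $\mathcal B$, $\varrho$] The exponential map \eqref{Phi}, its base locus, and $\cos^2t$, \S\ref{ssbase}.
\end{description}

\end{document}
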